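\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\hf}{\hat f}
\newcommand{\jx}{\langle\xi\rangle}
\newcommand{\pr}[1]{\langle\!\langle #1\rangle\!\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Stochastic 1D Vlasov--Poisson system]
{Stochastic 1D Vlasov--Poisson system:\\ Landau damping for large data and quasilinear heating}
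\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vlasov--Poisson system on the circle, repulsive or attractive, under an external force which is white in time and has finitely many Fourier modes. The force may be arbitrarily weak, and the initial state is any bounded probability density with finite energy. We prove that the self-consistent field $E$ is damped, with the optimal rate $\EE\int_t^\infty\|E(s)\|_{L^\infty}^2ds\asymp t^{-1/2}$. As a consequence, the rescaled velocity distribution converges almost surely to the Maxwellian predicted by quasilinear theory. The proof combines an approximate conservation law, valid for all data, with a nonlinear stability estimate in a negative Sobolev norm.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

The purpose of this paper is to determine the long time behaviour of a collisionless plasma stirred by a random field, with no smallness or stability assumption on its initial state. The model is
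\begin{equation}\label{VP}
df+\big(v\,\partial_xf+E\,\partial_vf\big)dt+\sum_j\s_j(x)\,\partial_vf\circ dW^j=0,
\qquad \partial_xE=\lambda\Big(\int_\RR f\,dv-\frac1{2\pi}\Big),
\end{equation}
where $x$ belongs to the circle, $v\in\RR$, and the $W^j$ are finitely many independent Brownian motions. The case $\lambda>0$ describes electrons in a neutralizing background, and the case $\lambda<0$ describes gravitating matter. Equation \eqref{VP} contains no dissipation: its smooth solutions preserve every $L^p$ norm.

Without noise, the decay of $E$ is known as Landau damping. C.~Mouhot and C.~Villani \cite{MV} proved it for small analytic perturbations of stable homogeneous equilibria. J.~Bedrossian, N.~Masmoudi and C.~Mouhot \cite{BMM} treated Gevrey perturbations (see also \cite{GNR}). For general data there is no damping, as the nonlinear waves of I.~Bernstein, J.~Greene and M.~Kruskal \cite{BGK} show. Z.~Lin and C.~Zeng \cite{LZ} found such waves arbitrarily close to homogeneous equilibria in low Sobolev norms. J.~Bedrossian \cite{Be} showed that weak collisions restore damping for Sobolev perturbations which are small in terms of the collision frequency.

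The heating of a plasma by a random field is an equally classical subject, see P.~Sturrock \cite{St}. Quasilinear theory predicts that the velocity distribution follows a diffusion equation. This prediction has been justified when the field acting on the particles is prescribed. Y.~Elskens and E.~Pardoux \cite{EP} proved that the velocities of non-interacting particles, driven by a noise of the form used below, become independent Brownian motions in a scaling limit. C.~Bardos and N.~Besse \cite{BB} obtained a diffusion limit for the Vlasov equation in a given random field, and discussed the obstacles created by self-consistency. In the physics literature, T.~Adkins and A.~Schekochihin \cite{AS} and M.~Nastac et al.\ \cite{N1} used the Vlasov equation in a prescribed white-in-time field as a solvable model of plasma turbulence. The self-consistent problem is studied in \cite{N2} by phenomenological and numerical methods.

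Rigorous results which keep both the noise and the self-consistent field concern well-posedness. F.~Delarue, F.~Flandoli and D.~Vincenzi \cite{DFV} showed that noise prevents the collapse of point charges in dimension one, and J.~Bedrossian and S.~Papathanasiou \cite{BP} constructed local strong solutions. As far as we know, it has remained open whether the field in \eqref{VP} decays, and whether the quasilinear prediction holds for this equation, even for small data.

We answer both questions for all bounded data with finite energy and for every intensity of the noise. Theorem~\ref{th:damp} gives the damping of the field with the exact rate. It applies, in particular, to unstable equilibria and to the waves of \cite{BGK}. Theorem~\ref{th:heat} shows that the velocity distribution is almost surely asymptotic to a deterministic expanding Maxwellian. It also shows that the law of the whole velocity path of a test particle is absolutely continuous with respect to Wiener measure.

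Since the noise is weak, the nonlinear term cannot be treated as a perturbation from the start. The proof therefore has two parts. First, we show that on large velocity scales the self-consistent force is a time derivative, up to a small error. This is a normal form transformation in the sense of J.~Shatah \cite{Sh}, and the resonant denominator is cancelled by the law of action and reaction. It follows that every solution comes close to zero in a negative Sobolev norm, within a time which does not depend on the solution.

Second, we construct a Fourier weight which makes the square of this norm a supermartingale as long as it is small. Weights adapted to the Lyapunov exponent of a random flow were used for passive scalars by J.~Bedrossian, P.~Flynn and S.~Punshon-Smith \cite{BFP}. Our weight also has a jump, which plays the role of S.~Alinhac's ghost weight \cite{Al} and yields a velocity averaging estimate in the spirit of \cite{GLPS}. The regularity gained in this way absorbs the Coulomb nonlinearity.

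Section~\ref{s2} contains the hypotheses and the notion of solution. In Section~\ref{s3} we state the two theorems and derive the second from the first. Section~\ref{s4} reduces the upper bound in Theorem~\ref{th:damp} to two propositions by a stopping time argument. The first is proved in Section~\ref{s5}, together with the lower bound, and the second in Section~\ref{s6}. The existence of solutions is checked in the Appendix.

\section{Description of the model}\label{s2}

\subsection{Deterministic analog}
Let $\TT=\RR/2\pi\ZZ$. To a probability density $f$ on $\TT\times\RR$ we associate
\[
\rho(x)=\int_\RR f(x,v)\,dv,\qquad \rho_l=\int_\TT e^{-ilx}\rho(x)\,dx,\qquad E=-G'*\rho ,
\]
where the potential $G$ satisfies the following hypothesis.
\medskip

\noindent\textbf{Condition (G):} {\it The function $G:\TT\to\RR$ is even and continuous, and its distributional second derivative is a finite signed measure.}
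\medskip

Thus $G'$ is odd, bounded, and continuous off a countable set. Writing $E=\sum_{l\neq0}E_le^{ilx}$, we have
\begin{equation}\label{E-bnd}
\|E\|_{L^\infty}\le C,\qquad |E_l|\le C|l|^{-1}|\rho_l|,\qquad \|\partial_xE\|_{L^3}\le C\|\rho\|_{L^3}.
\end{equation}

\begin{remark}{\rm
System \eqref{VP} corresponds to $G(y)=\frac{\lambda}{2\pi}\sum_{l\ne0}l^{-2}e^{ily}$, with any $\lambda\in\RR$. Condition {\bf (G)} also covers the screened Coulomb potential and the Hamiltonian mean field model $G(y)=\lambda\cos y$.}
\end{remark}

\subsection{Noise}
We assume that the external field is statistically homogeneous in space.
\medskip

\noindent\textbf{Condition (S):} {\it There are a finite non-empty set $\Lambda$ of positive integers and numbers $a_l>0$ such that the family $(\s_j)$ consists of the functions $a_l\cos lx$ and $a_l\sin lx$, $l\in\Lambda$.}
\medskip

One mode with an arbitrarily small amplitude is allowed. We put
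\[
q=\sum_{l\in\Lambda}a_l^2,\qquad \nu=\sum_{l\in\Lambda}l^2a_l^2,\qquad l_*=\max\Lambda,\qquad
S(y)=\sum_{l\in\Lambda}a_l^2(1-\cos ly)\ge0 ,
\]
so that $\sum_j\s_j(x)\s_j(x')=q-S(x-x')$.

\subsection{Basic problem}
Fix $F>0$. Let $(\Omega,\cF,(\cF_t),\PP)$ satisfy the usual conditions and carry independent $(\cF_t)$-Brownian motions $W^j$. A \emph{solution} is an adapted, weakly continuous process $f(t)$, $t\ge0$, whose values are probability densities on $\TT\times\RR$, with the following properties. First, for every $T>0$,
\begin{equation}\label{class}
0\le f\le F,\qquad \EE\sup_{t\le T}K(t)<\infty,\qquad\text{where } K(t)=\iint v^2f(t)\,dx\,dv .
\end{equation}
Second, the It\^o form of \eqref{VP} holds: for every $\varphi\in C_c^\infty(\TT\times\RR)$,
\begin{equation}\label{weak}
d\langle\varphi,f\rangle=\Big\langle v\,\partial_x\varphi+E\,\partial_v\varphi+\frac q2\,\partial_v^2\varphi,\,f\Big\rangle dt+\sum_j\langle\s_j\partial_v\varphi,f\rangle\,dW^j .
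\end{equation}
By \eqref{class} and a cut-off in $v$, this identity extends to smooth test functions which are bounded together with their derivatives. They may also depend on time. Our results hold for every solution, so uniqueness plays no role.

Unless stated otherwise, the positive constants $c,C$ depend only on $G$, $(a_l)$ and $F$. For a stopping time $\tau$ we write $\EE_\tau=\EE(\,\cdot\,|\cF_\tau)$.

\subsection{Fourier variables}
For $\xi=(k,\eta)\in\ZZ\times\RR$ let $\hf(\xi)=\iint e^{-i(kx+\eta v)}f\,dx\,dv$. We write $\int d\xi$ for $\sum_k\int d\eta$, $|\cdot|_2$ for the corresponding $L^2$ norm, and $\jx=(1+|\xi|^2)^{1/2}$. Note that
\[
|\hf|\le1,\qquad \hf(k,0)=\rho_k,\qquad |\hf|_2^2=4\pi^2\|f\|_{L^2}^2\le4\pi^2F .
\]
The function $\hf$ is $C^1$ in $\eta$ by \eqref{class}, and \eqref{weak} gives
\begin{equation}\label{four}
d\hf=\Big[k\,\partial_\eta\hf-\frac q2\eta^2\hf-i\eta\,\widehat{Ef}\Big]dt-i\eta\sum_j\widehat{\s_jf}\,dW^j .
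\end{equation}
Condition {\bf (S)} implies
\begin{equation}\label{qv}
\sum_j|\widehat{\s_jf}(k,\eta)|^2=\frac12\sum_{l\in\Lambda}a_l^2\big(|\hf(k+l,\eta)|^2+|\hf(k-l,\eta)|^2\big).
\end{equation}
Given $\beta\in(0,1)$, set $p(\xi)=|\xi|^2\jx^{-2-\beta}$ and
\begin{equation}\label{D-def}
\cB=\int p\,|\hf|^2d\xi,\qquad \cT=\sum_{k\ne0}|k|^{1-\beta}|\rho_k|^2,\qquad \cD=\cB+\cT .
\end{equation}
We always have $\cB\le C$. By \eqref{E-bnd} and the Cauchy--Schwarz inequality,
\begin{equation}\label{E-T}
\|E\|_{L^\infty}^2+\Big\|\rho-\frac1{2\pi}\Big\|_{L^2}^2\le C\,\cT .
\end{equation}

\section{Main results}\label{s3}

Our first result is the damping of the field and of the density fluctuations.

\begin{theorem}\label{th:damp}
Assume {\bf (G)} and {\bf (S)}, and let $F>0$. There exist $\beta\in(0,1)$ and $C>0$ such that every solution satisfies $\EE\int_t^\infty\cD(s)\,ds\le C(1+t)^{-1/2}$ for all $t\ge0$. In particular,
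\begin{equation}\label{upper}
\EE\int_t^\infty\Big(\|E(s)\|_{L^\infty}^2+\Big\|\rho(s)-\frac1{2\pi}\Big\|_{L^2}^2\Big)ds\le\frac{C}{\sqrt{1+t}} .
\end{equation}
Conversely, there is $t_0$, depending also on the law of $f(0)$, such that
\begin{equation}\label{lower}
\EE|\rho_l(t)|^2\ge c\,t^{-3/2}\qquad\text{for all } l\in\Lambda\text{ and } t\ge t_0 .
\end{equation}
\end{theorem}

For system \eqref{VP} with $\lambda\ne0$ we have $|E_l|=|\lambda\rho_l|/(2\pi|l|)$. Hence $\EE\int_t^\infty\|E\|_{L^\infty}^2ds$ is exactly of order $t^{-1/2}$, for every solution.

The second result describes the velocities.

\begin{theorem}\label{th:heat}
Assume {\bf (G)} and {\bf (S)}, and let $f$ be a solution.

{\rm (i)} Almost surely, for every bounded continuous function $\phi$ on $\RR$,
\[
\lim_{t\to\infty}\iint\phi\Big(\frac v{\sqrt t}\Big)f(t,x,v)\,dx\,dv=\frac1{\sqrt{2\pi q}}\int_\RR\phi(u)\,e^{-u^2/(2q)}du .
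\]

{\rm (ii)} Let $(X,V)$ be any continuous adapted solution to
\[
dX=V\,dt,\qquad dV=E(t,X)\,dt+\sum_j\s_j(X)\,dW^j,\qquad V(0)=v_0\in\RR .
\]
There is a standard Brownian motion $B$ such that
\[
\EE\sup_{s\le t}|V(s)-v_0-\sqrt q\,B(s)|\le C(1+t)^{1/4}.
\]
The law of $V$ on $C([0,\infty);\RR)$ has relative entropy at most $C$ with respect to the law of $v_0+\sqrt q\,B$. In particular, it is absolutely continuous with respect to that law.
\end{theorem}

\begin{remark}{\rm
The constant in \eqref{upper} depends on the initial state only through $F$. It cannot remain bounded as the noise vanishes, in view of the waves of \cite{BGK}. The upper bound is integrated in time, and we do not claim pathwise decay of $E(t)$ at every time. Both parts of the proof use that the space is one-dimensional, and we do not treat higher dimensions.}
\end{remark}

\noindent{\bf Proof of Theorem \ref{th:heat}.}
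Applying \eqref{upper} and the Cauchy--Schwarz inequality on dyadic intervals, we get
\begin{equation}\label{E-L1}
\EE\int_0^t\|E(s)\|_{L^\infty}ds\le C(1+t)^{1/4}.
\end{equation}
Since the integral increases with $t$, the Borel--Cantelli lemma along $t=2^n$ shows that it is $o(\sqrt t)$ almost surely.

Let $h(t,\eta)=\hf(t,0,\eta)$. Equation \eqref{four} with $k=0$ yields
\[
\big|h(t,\eta)-e^{-q\eta^2t/2}h(0,\eta)\big|\le|\eta|\int_0^t\|E(s)\|_{L^\infty}ds+|I(t,\eta)|,
\]
where
\[
I(t,\eta)=\eta\sum_j\int_0^te^{q\eta^2s/2}\,\widehat{\s_jf}(s,0,\eta)\,dW^j(s).
\]
Fix $A\ge1$ and put
\[
Y_n=\int_{|\eta|\le A2^{-n/2}}\ \sup_{t\le2^{n+1}}|I(t,\eta)|^2\,d\eta .
\]
In this range of $t$ and $\eta$ the exponential in $I$ is at most $e^{qA^2}$. Moreover, $p(\pm l,\eta)\ge c_A$ for $l\in\Lambda$ and $|\eta|\le A$. Doob's inequality, \eqref{qv} and Theorem~\ref{th:damp} therefore give
\[
\EE Y_n\le C_A2^{-n}\,\EE\int_0^\infty\cB(s)\,ds\le C_A2^{-n}.
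\]
Hence $2^{n/2}Y_n\to0$ almost surely. For $2^n\le t\le2^{n+1}$ we have
\[
\int_{-A}^A|I(t,\theta/\sqrt t)|^2d\theta\le2^{(n+1)/2}Y_n .
\]
Consequently, almost surely, the functions $\theta\mapsto h(t,\theta/\sqrt t)$ converge to $e^{-q\theta^2/2}$ in $L^2_{\rm loc}(\RR)$. They are the Fourier transforms of the rescaled velocity distributions. This gives (i) when $\hat\phi\in C_c^\infty$. Such functions are dense in $C_0(\RR)$ and the limit is a probability measure, so (i) holds in general.

For (ii), note that $\sum_j\s_j^2=q$. By L\'evy's theorem, $B=q^{-1/2}\sum_j\int_0^\cdot\s_j(X)\,dW^j$ is a Brownian motion, and
\[
V(t)=v_0+\sqrt q\,B(t)+\int_0^tE(s,X(s))\,ds .
\]
The first bound follows from \eqref{E-L1}. Since $E$ is bounded, Girsanov's theorem gives for each $T$ a probability ${\mathbb Q}_T$ under which $q^{-1/2}(V-v_0)$ is a Brownian motion on $[0,T]$. The entropy of $\PP$ relative to ${\mathbb Q}_T$ equals
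\[
\frac1{2q}\,\EE\int_0^T|E(s,X(s))|^2ds\le C .
\]
Relative entropy does not increase under measurable maps, and the entropy of the law of $V$ is the supremum of the entropies of its restrictions to $[0,T]$. This proves (ii). \qed

\section{Preliminary step in the proof of Theorem \ref{th:damp}}\label{s4}

In Section~\ref{s6} we construct an exponent $\beta\in(0,1)$ and a weight $m$ with
\begin{equation}\label{m-size}
c\,\jx^{-\beta}\le m(\xi)\le C\jx^{-\beta}.
\end{equation}
From now on \eqref{D-def} is understood with this $\beta$, and we set
\[
\cM(t)=\int m(\xi)\,|\hf(t,\xi)|^2d\xi .
\]
The region $|\xi|>N$ contributes at most $CN^{-\beta}$ to this integral. Thus $\cM$ is a continuous process, and $\cB\le C\cM\le C$. The upper bound rests on the following two statements.

\begin{prop}\label{pr:av}
For every $\delta>0$ there is $T>0$, depending only on $\delta$, $G$, $(a_l)$ and $F$, such that for every bounded stopping time $\tau$,
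\[
\EE_\tau\,\frac1T\int_\tau^{\tau+T}\cM(t)\,dt\le\delta .
\]
\end{prop}

\begin{prop}\label{pr:stab}
For every bounded stopping time $\tau$ and every $T>0$,
\begin{equation}\label{apriori}
\EE_\tau\int_\tau^{\tau+T}\cD(t)\,dt\le C(1+T).
\end{equation}
Moreover, there are constants $c_0,\delta_0>0$ with the following property. If $\tau\le\tau'$ are bounded stopping times and $\cM(t)\le\delta_0$ for $\tau\le t<\tau'$, then
\begin{equation}\label{lyap}
\EE_\tau\Big[\cM(\tau')+c_0\int_\tau^{\tau'}\cD(t)\,dt\Big]\le\cM(\tau).
\end{equation}
\end{prop}

Let us deduce the upper bound in Theorem~\ref{th:damp}. Fix a horizon $T_*$. For stopping times $\tau\le T_*$ put
\[
U(\tau)=\EE_\tau\int_\tau^{T_*}\cD(t)\,dt,\qquad U_*=\sup_\tau\|U(\tau)\|_{L^\infty(\Omega)} .
\]
By \eqref{apriori}, $U_*$ is finite. We show that it is bounded independently of $T_*$.

Let $\tau'=\inf\{t\ge\tau:\cM(t)\ge\delta_0\}\wedge T_*$. On $\{\tau'<T_*\}$ we have $\cM(\tau')\ge\delta_0$, so \eqref{lyap} gives $\PP(\tau'<T_*\,|\,\cF_\tau)\le\cM(\tau)/\delta_0$. Splitting the integral at $\tau'$ and using \eqref{lyap} again, we obtain
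\begin{equation}\label{U-M}
U(\tau)\le\Big(\frac1{c_0}+\frac{U_*}{\delta_0}\Big)\cM(\tau).
\end{equation}
Now take $T$ from Proposition~\ref{pr:av} with $\delta=\delta_0/2$. For $0\le s\le T$, we use \eqref{apriori} on $[\tau,\tau+s]$ and \eqref{U-M} at time $(\tau+s)\wedge T_*$. Since $U(T_*)=0$, this yields
\[
U(\tau)\le C(1+T)+\Big(\frac1{c_0}+\frac{U_*}{\delta_0}\Big)\EE_\tau\cM(\tau+s).
\]
Averaging over $s\in[0,T]$ gives $U_*\le C(1+T)+\delta_0/(2c_0)+U_*/2$. Hence $U_*\le C$. Letting $T_*\to\infty$ in \eqref{U-M}, we arrive at
\begin{equation}\label{u-M}
u(t):=\EE\int_t^\infty\cD(s)\,ds\le C\,\EE\cM(t)\le C .
\end{equation}

We conclude by the Fourier splitting argument of J.~Nash \cite{Na}. Let $0<r\le1$. The set $\{k=0,\ |\eta|\le r\}$ contributes at most $Cr$ to $\cM$, because $|\hf|\le1$. Outside this set $m\le Cr^{-2}p$. Thus $\cM\le C(r+r^{-2}\cB)$. Since $\cB\le C$, we may take $r=c\,\cB^{1/3}$, and we get $\cM^3\le C\cB\le C\cD$. By Jensen's inequality and \eqref{u-M}, for almost every $t$,
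\[
-u'(t)=\EE\cD(t)\ge c\,(\EE\cM(t))^3\ge c\,u(t)^3 .
\]
Therefore $u(t)\le C(1+t)^{-1/2}$, and \eqref{upper} follows from \eqref{E-T}.

\section{Time averages}\label{s5}

For a function $\Phi$ of two points $(x,v)$ and $(x',v')$, let $\pr{\Phi}$ denote its integral against $f(t,x,v)f(t,x',v')$. We write $y=x-x'$, $w=v-v'$ and, as before, $h(t,\eta)=\hf(t,0,\eta)$. In this section $O(\cdot)$ stands for an adapted term whose bound has a deterministic constant $C$.

The next lemma says that, for small $\eta$, the self-consistent field can be removed from the equation for $h$ to leading order.

\begin{lemma}\label{le:nf}
For $0<|\eta|\le1$ there is a continuous adapted process $\tilde h=h(\cdot,\eta)+O(\eta^2)$ such that
\begin{equation}\label{nf}
d|\tilde h|^2=\big[-\eta^2\pr{S(y)\cos\eta w}+O(|\eta|^3)\big]dt+\sum_jO(1)\,dW^j .
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\omega(v,v')=\int_0^1e^{-i\eta(sv+(1-s)v')}ds,\qquad\text{so that}\qquad e^{-i\eta v}-e^{-i\eta v'}=-i\eta\,w\,\omega .
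\]
Since $G'$ is odd, exchanging the two points shows that the nonlinear term in \eqref{four} for $k=0$ equals
\begin{equation}\label{sym}
i\eta\pr{G'(y)e^{-i\eta v}}=\frac{i\eta}2\pr{G'(y)(e^{-i\eta v}-e^{-i\eta v'})}=\frac{\eta^2}2\pr{w\,G'(y)\,\omega}.
\end{equation}

Put $\Gamma=\pr{G(y)\omega}$. We claim that
\begin{align*}
d\Gamma={}&\pr{w\,G'(y)\,\omega}\,dt+\pr{G(y)\big(E(x)\partial_v+E(x')\partial_{v'}\big)\omega}\,dt\\
&+\pr{G(y)\big(\tfrac q2\partial_v^2+\tfrac q2\partial_{v'}^2+(q-S(y))\partial_v\partial_{v'}\big)\omega}\,dt\\
&+\sum_j\pr{G(y)\big(\s_j(x)\partial_v+\s_j(x')\partial_{v'}\big)\omega}\,dW^j .
\end{align*}
If $G$ is replaced by its Fej\'er mean $G_n$, then $\Gamma$ is a finite combination of the integrals $\int_0^1\hf(-k,s\eta)\hf(k,(1-s)\eta)\,ds$, and the formula follows from \eqref{four} and It\^o's product rule. We may let $n\to\infty$, because $G_n\to G$ uniformly, $G_n'\to G'$ boundedly almost everywhere, and $|w\omega|\le2/|\eta|$.

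Each derivative of $\omega$ brings a factor $\eta$, and $E$ is bounded. Hence
\[
d\Gamma=\big[\pr{w\,G'(y)\,\omega}+O(|\eta|)\big]dt+\sum_jO(|\eta|)\,dW^j .
\]
In view of \eqref{sym}, the process $\tilde h=h-\eta^2\Gamma/2$ satisfies
\[
d\tilde h=\Big[-\frac q2\eta^2h+O(|\eta|^3)\Big]dt+\sum_j\big[-i\eta\,\widehat{\s_jf}(0,\eta)+O(|\eta|^3)\big]dW^j .
\]
It remains to apply It\^o's formula to $|\tilde h|^2$ and to use the identities
\[
|h|^2=\pr{\cos\eta w},\qquad \sum_j|\widehat{\s_jf}(0,\eta)|^2=\pr{(q-S(y))\cos\eta w}.\qedhere
\]
\end{proof}

\noindent{\bf Proof of Proposition \ref{pr:av}.}
Let $T\ge1$, and write ${\rm Av}(Z)=\EE_\tau T^{-1}\int_\tau^{\tau+T}Z(t)\,dt$. Since $\tilde h$ and $S$ are bounded, \eqref{nf} implies
\[
\big|{\rm Av}\,\pr{S(y)\cos\eta w}\big|\le C\Big(|\eta|+\min\Big\{1,\frac1{T\eta^2}\Big\}\Big),\qquad 0<|\eta|\le1 .
\]
We integrate this inequality against the probability density $R(1-R|\eta|)_+$, where $R=T^{1/4}$. The right-hand side gives at most $C(R^{-1}+RT^{-1/2})$. The cosine transform of this density is ${\rm sinc}^2(w/2R)$, where ${\rm sinc}\,s=s^{-1}\sin s$. It is non-negative, and at least $1/2$ for $|w|\le R$. As $S\ge0$, we obtain
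\begin{equation}\label{virial}
{\rm Av}\,\pr{S(y)1_{\{|w|\le T^{1/4}\}}}\le CT^{-1/4}.
\end{equation}

Let $\mu_r=\pr{1_{\{|w|\le r\}}}$, and let $\ell(\kappa)$ be the Lebesgue measure of $\{y\in\TT:S(y)\le\kappa\}$. Since $S$ has finitely many zeros, $\ell(\kappa)\to0$ as $\kappa\to0$. The bound $f\le F$ gives
\[
\mu_r\le\kappa^{-1}\pr{S(y)1_{\{|w|\le r\}}}+2rF\ell(\kappa).
\]
Furthermore, for $N\ge1$ and every $k$,
\begin{align*}
\int_{-N}^N|\hf(k,\eta)|^2d\eta&\le2\int\Big(1-\frac{|\eta|}{2N}\Big)_+|\hf(k,\eta)|^2d\eta\\
&=4N\pr{e^{-iky}\,{\rm sinc}^2(Nw)}\le4N\big(\mu_r+(Nr)^{-2}\big).
\end{align*}
Summing over $|k|\le N$ and using \eqref{m-size}, we get $\cM\le C(N^{-\beta}+r^{-2}+N^2\mu_r)$. Together with \eqref{virial}, this shows that for $r\le T^{1/4}$,
\[
{\rm Av}(\cM)\le C\big(N^{-\beta}+r^{-2}+N^2r\,\ell(\kappa)+N^2\kappa^{-1}T^{-1/4}\big).
\]
We choose first $N$ and $r$ large, then $\kappa$ small, and finally $T$ large. \qed
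\medskip

\noindent{\bf Proof of the lower bound \eqref{lower}.}
Lemma~\ref{le:nf} gives, for $|\eta|\le1$,
\[
\EE|h(s,\eta)|^2\ge\EE|h(0,\eta)|^2-C\eta^2(1+s).
\]
Also $\EE|h(0,\eta)|^2\to1$ as $\eta\to0$. Thus there is $c_1>0$ such that, with $\theta=c_1t^{-1/2}$ and $t$ large,
\[
\EE|h(s,\eta)|^2\ge\tfrac12\qquad\text{for } s\le t,\ |\eta|\le l_*\theta .
\]
Fix $l\in\Lambda$ and apply \eqref{four} on $[t-\theta,t]$ along the line $k=l$, $\eta=\eta_s:=l(t-s)$. The transport term disappears, and
\[
\rho_l(t)=\hf(t-\theta,l,l\theta)+Z+O(\theta^2),\qquad Z=-i\sum_j\int_{t-\theta}^t\eta_s\,\widehat{\s_jf}(s,l,\eta_s)\,dW^j(s).
\]
By \eqref{qv},
\[
\EE|Z|^2\ge\frac{a_l^2}2\int_{t-\theta}^t\eta_s^2\,\EE|h(s,\eta_s)|^2ds\ge c\,\theta^3 .
\]
Since $Z$ is orthogonal to $L^2(\cF_{t-\theta})$, we conclude that $\|\rho_l(t)\|_{L^2(\Omega)}\ge c\,\theta^{3/2}-C\theta^2$. This gives \eqref{lower}. \qed

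\section{Proof of the stability estimate}\label{s6}

It remains to construct $m$ and to prove Proposition~\ref{pr:stab}. For a function $n$ on $\ZZ\times(\RR\setminus\{0\})$ set
\begin{align*}
\cA n(k,\eta)&=-k\,\partial_\eta n(k,\eta)+\frac{\eta^2}2\sum_{l\in\Lambda}a_l^2\big(n(k+l,\eta)+n(k-l,\eta)-2n(k,\eta)\big),\\
[n]_k&=n(k,0+)-n(k,0-).
\end{align*}
Suppose that $n$ is real, has bounded support, and is smooth up to $\eta=0$ on either side. We apply It\^o's formula to $|\hf|^2$, using \eqref{four} and \eqref{qv}. Then we multiply by $n$, integrate over $\xi$, and integrate the transport term by parts on each half-line. This yields
\begin{equation}\label{ito}
d\int n|\hf|^2d\xi=\Big[\int(\cA n)|\hf|^2d\xi-\sum_kk\,[n]_k|\rho_k|^2+\cN(n,E)\Big]dt+d\zeta_n .
\end{equation}
Here $\zeta_n$ is a sum of stochastic integrals with bounded integrands, and for a real function $g$ on $\TT$,
\[
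\cN(n,g)=2\int\eta\,n\;{\rm Im}\big(\widehat{gf}\;\overline{\hf}\,\big)\,d\xi .
\]

\subsection{Construction of the weight}

\begin{lemma}\label{le:weight}
There exist $\beta\in(0,1)$ and a function $m$ on $\RR\times(\RR\setminus\{0\})$, smooth up to $\eta=0$ on either side, such that \eqref{m-size} holds and
\begin{gather}
|\partial^\alpha m(\xi)|\le C\jx^{-\beta-|\alpha|}\qquad\text{for } |\alpha|\le2,\label{m-symb}\\
\cA m\le-c\,p\quad\text{on }\ZZ\times(\RR\setminus\{0\}),\qquad k\,[m]_k\ge c\,|k|^{1-\beta}\quad\text{for } k\in\ZZ .\label{m-super}
\end{gather}
\end{lemma}

\begin{proof}
{\it Large frequencies.} For large $|\xi|$ the operator $\cA$ is close to
\[
\cA_0=-k\,\partial_\eta+\frac\nu2\,\eta^2\partial_k^2 .
\]
Let $\gamma=(\nu/4)^{1/3}$. In the coordinates $X=k-\gamma\eta$, $Y=\gamma\eta$ we have
\[
\cA_0=\gamma(X+Y)(\partial_X-\partial_Y)+2\gamma Y^2\partial_X^2 .
\]
With $P=X^2+Y^2$ and $\psi=(X^2-Y^2)^2/P^2$, a direct computation gives
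\[
\cA_0\big(\tfrac12\log P\big)=\gamma\,\frac{X^2-Y^2}P+2\gamma Y^2\,\frac{Y^2-X^2}{P^2}=\gamma\psi .
\]
The functions $\psi$ and $\cA_0\psi$ are smooth away from the origin and homogeneous of degree zero. At the zeros of $\psi$, where $X=\pm Y$, we have $\nabla\psi=0$ and $\cA_0\psi=2\gamma Y^2\partial_X^2\psi=4\gamma$. By compactness of the unit circle, $L=\frac12\log P+\e_1\psi$ satisfies $\cA_0L\ge c$ if $\e_1>0$ is small.

The function $m_0=e^{-\beta L}$ is positive and homogeneous of degree $-\beta$. Since $\eta\,\partial_kL$ is bounded, we can fix $\beta\in(0,1)$ so small that
\[
\cA_0m_0=m_0\Big(-\beta\cA_0L+\frac\nu2\beta^2\eta^2(\partial_kL)^2\Big)\le-c\,|\xi|^{-\beta}.
\]
By Taylor's formula, $|\cA m_0-\cA_0m_0|\le C|\xi|^{-\beta-2}$ for $|\xi|\ge2l_*$. Hence there is $r_1\ge2l_*$ such that $\cA m_0\le-c|\xi|^{-\beta}$ for $|\xi|\ge r_1$.

Choose $s_0>0$ such that $m_0>2s_0$ on $0<|\xi|\le r_1+l_*$. Let $\Phi$ be smooth, concave and non-decreasing, equal to the identity on $[0,s_0]$ and constant on $[2s_0,\infty)$. Then $m_1=\Phi(m_0)$ extends smoothly to $\RR^2$ and is comparable to $\jx^{-\beta}$. We have $\cA m_1=0$ for $|\xi|\le r_1$. For $|\xi|\ge r_1$, concavity gives $\cA m_1\le\Phi'(m_0)\cA m_0$. Thus $\cA m_1\le0$ everywhere, and $\cA m_1\le-c|\xi|^{-\beta}$ outside some ball $|\xi|\le r_2$.

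{\it Bounded frequencies.} Note that $\cA(k\eta-k^2)=-k^2-\nu\eta^2$. Let $m_2\in C_c^\infty(\RR^2)$ agree with $k\eta-k^2$ on $|\xi|\le r_2+l_*$. The function $\cA m_2$ is bounded and has bounded support. So for small $\e_2>0$ the sum $m_1+\e_2m_2$ is still comparable to $\jx^{-\beta}$, and $\cA(m_1+\e_2m_2)\le-c\,p$.

{\it The jump.} Let $m_3={\rm sgn}(\eta)\,k\,\jx^{-1-\beta}$. It satisfies \eqref{m-symb}, and
\[
k\,[m_3]_k=2k^2(1+k^2)^{-(1+\beta)/2}.
\]
For integer $k$ and $\eta\ne0$,
\[
|\cA m_3|\le C|k|\jx^{-1-\beta}+C\eta^2\jx^{-2-\beta}\le C\,p ,
\]
because either $k=0$ or $|\xi|\ge1$. Hence $m=m_1+\e_2m_2+\e_3m_3$ has all the required properties when $\e_3>0$ is small.
\end{proof}

\subsection{Estimate of the nonlinear term}
Let $\chi$ be smooth and radial on $\RR^2$, with $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. From now on $N$, $N_0$ and $\Theta$ are powers of $2$. We set
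\[
m_{\le N}=\chi(\xi/N)\,m,\qquad m_N=m_{\le N}-m_{\le N/2}.
\]
For $g=\sum_{l\ne0}g_le^{ilx}$ put $\|g\|_*^2=\sum_l|l|^{3-\beta}|g_l|^2$. We write $g_{\le J}$ and $g_{>J}$ for the parts of $g$ with $|l|\le J$ and $|l|>J$.

Let $\Psi$ be the primitive of $\rho-\frac1{2\pi}$ with mean zero. Then
\begin{equation}\label{Psi}
\|\Psi\|_{L^\infty}\le C\min\{1,\cT^{1/2}\},\qquad \|E\|_*\le C\,\cT^{1/2}.
\end{equation}

\begin{lemma}\label{le:tri}
Let $f\le F$ be a probability density and put $b=\cB^{1/2}$. For every $\e>0$ there are $N_0$ and $C_\e$, independent of $f$, such that for all $N\ge N_0$ and all real $g$ with mean zero and $\|g\|_*<\infty$,
\[
|\cN(m_{\le N},g)|\le\|g\|_*\Big[\e\,b+C_\e\big(b^2+\|\Psi\|_{L^\infty}^{1/2}\,b^{3/4}\big)\Big].
\]
\end{lemma}

\begin{proof}
We use two expressions for $\cN$. Since $\widehat{gf}(k,\eta)=\sum_lg_l\hf(k-l,\eta)$ and $g_{-l}=\overline{g_l}$, a change of summation indices gives the commutator form
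\begin{equation}\label{comm}
\cN(n,g)=-i\sum_lg_l\int\eta\,\big(n(k,\eta)-n(k-l,\eta)\big)\hf(k-l,\eta)\,\overline{\hf(k,\eta)}\,d\xi .
\end{equation}
On the other hand, Plancherel's theorem gives
\begin{equation}\label{direct}
|\cN(n,g)|\le4\pi\,\|gf\|_{L^2}\,|\eta\,n\hf|_2 .
\end{equation}
We apply \eqref{comm} to the low modes of $g$ and \eqref{direct} to the high ones.

For $J\ge1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{g-low}
\sum_{|l|\le J}|l|\,|g_l|\le CJ^{\beta/2}\|g\|_* .
\end{equation}
We also have $\|g_{>J}\|_{L^2}\le CJ^{(\beta-3)/2}\|g\|_*$ and $\|g_{>J}'\|_{L^2}\le CJ^{(\beta-1)/2}\|g\|_*$. Using $f\le F$ and $\rho=\frac1{2\pi}+\Psi'$, and integrating by parts, we get
\[
\|g_{>J}f\|_{L^2}^2\le F\int g_{>J}^2\,\rho\,dx=\frac F{2\pi}\int g_{>J}^2\,dx-2F\int\Psi\,g_{>J}\,g_{>J}'\,dx .
\]
Therefore
\begin{equation}\label{g-high}
\|g_{>J}f\|_{L^2}\le CJ^{\beta/2-1}\big(J^{-1/2}+\|\Psi\|_{L^\infty}^{1/2}\big)\|g\|_* .
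\end{equation}

Let $4\le\Theta\le N_0$, to be chosen below. We decompose $m_{\le N}$ into $m_{\le N_0}$ and the blocks $m_M$, where $M$ is a power of $2$ with $N_0<M\le N$.
\smallskip

{\it Bound for the blocks $m_M$.} Put
\[
\phi_M^2=\int_{M/4\le|\xi|\le4M}|\hf|^2d\xi,\qquad b_M=M^{-\beta/2}\phi_M .
\]
The annuli have bounded overlap, so $\sum_M\phi_M^2\le C$ and $\sum_Mb_M^2\le Cb^2$. Moreover $b_M\le C\min\{b,M^{-\beta/2}\}\le Cb^{3/4}M^{-\beta/8}$, whence $\sum_Mb_M\le Cb^{3/4}$.

Take $J=M/\Theta$. The weight $m_M$ is supported in $M/2\le|\xi|\le2M$. If $|l|\le J$, the integrand in \eqref{comm} therefore vanishes unless both $(k,\eta)$ and $(k-l,\eta)$ lie in the annulus defining $\phi_M$. By \eqref{m-symb},
\[
|\eta|\,|m_M(k,\eta)-m_M(k-l,\eta)|\le C|l|M^{-\beta}.
\]
Thus \eqref{comm} and \eqref{g-low} give
\[
|\cN(m_M,g_{\le J})|\le CJ^{\beta/2}M^{-\beta}\phi_M^2\|g\|_*=C\Theta^{-\beta/2}\phi_Mb_M\|g\|_* .
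\]
Since $|\eta\,m_M\hf|_2\le CM^{1-\beta/2}b_M$, inequalities \eqref{direct} and \eqref{g-high} give
\[
|\cN(m_M,g_{>J})|\le C\Theta\big((\Theta/M)^{1/2}+\|\Psi\|_{L^\infty}^{1/2}\big)b_M\|g\|_* .
\]
Summing over $M$, we obtain
\begin{equation}\label{blocks}
\sum_{M>N_0}|\cN(m_M,g)|\le C\|g\|_*\Big[\big(\Theta^{-\beta/2}+\Theta^{3/2}N_0^{-1/2}\big)b+\Theta\,\|\Psi\|_{L^\infty}^{1/2}\,b^{3/4}\Big].
\end{equation}
We fix $\Theta$, and then $N_0$, so that the coefficient of $b\,\|g\|_*$ is at most $\e/2$.
\smallskip

{\it Bound for $m_{\le N_0}$.} On the support of this weight, $\eta^2m^2\le C_{N_0}\,p$. By \eqref{direct}, \eqref{g-high} and \eqref{Psi},
\[
|\cN(m_{\le N_0},g_{>J})|\le C_{N_0}J^{\beta/2-1}\,b\,\|g\|_*\le\frac\e2\,b\,\|g\|_*
\]
for a large $J$, which we now fix.

For $g_{\le J}$ we use \eqref{comm}. Only frequencies of modulus at most $2N_0+J$ occur. Since $l\ne0$, at least one of $k$ and $k-l$ is non-zero, and at that frequency $p\ge c_\e$. At the other frequency $p\ge c_\e\eta^2$. Hence $|\eta|\le C_\e\,p(k,\eta)^{1/2}p(k-l,\eta)^{1/2}$, and the Cauchy--Schwarz inequality gives
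\[
|\cN(m_{\le N_0},g_{\le J})|\le C_\e\,b^2\|g\|_* .
\]
These two bounds and \eqref{blocks} prove the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{pr:stab}}
Let $\cM_N=\int m_{\le N}|\hf|^2d\xi$, and let $\cD_N$ be defined as $\cD$ with all frequencies restricted to $|\xi|\le N$. Then $\cM_N\to\cM$ uniformly and $\cD_N\uparrow\cD$.

For large $N$, \eqref{m-symb} and Taylor's formula give
\[
|\cA m_{\le N}-\chi(\xi/N)\,\cA m|\le CN^{-\beta}.
\]
Indeed, the difference vanishes unless $|\xi|$ is of order $N$. It consists of the term $-k\,m\,\partial_\eta[\chi(\xi/N)]$ and of terms in which $\eta^2$ multiplies two differences in $k$, each of which gains a factor $N^{-1}$.

By \eqref{ito} and \eqref{m-super}, there is thus $c_2>0$ such that, for bounded stopping times $\tau\le\tau'$,
\begin{equation}\label{trunc}
\EE_\tau\Big[\cM_N(\tau')+c_2\int_\tau^{\tau'}\cD_N\,dt\Big]\le\cM_N(\tau)+\EE_\tau\int_\tau^{\tau'}\big(|\cN(m_{\le N},E)|+CN^{-\beta}\big)dt .
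\end{equation}
\smallskip

{\it Proof of \eqref{apriori}.} We do not yet know that $\cT$ is finite, so we split $E=E_{\le N}+E_{>N}$. By \eqref{E-bnd}, $\|E_{\le N}\|_*\le C\cD_N^{1/2}$. Since $b$ and $\Psi$ are bounded, Lemma~\ref{le:tri} with $\e=1$ gives
\[
|\cN(m_{\le N},E_{\le N})|\le C\cD_N^{1/2}\le\frac{c_2}2\,\cD_N+C .
\]
For the tail, we optimize the inequality $\rho(x)\le2FR+R^{-2}\int v^2f\,dv$ over $R$ and get $\|\rho\|_{L^3}^3\le CK$. Jackson's inequality and the theorem of M.~Riesz on partial sums of Fourier series (see \cite{Zy}) give $\|E_{>N}\|_{L^3}\le CN^{-1}\|\partial_xE\|_{L^3}$. Hence, by H\"older's inequality and \eqref{E-bnd},
\[
\|E_{>N}f\|_{L^2}^2\le F\,\|E_{>N}\|_{L^3}^2\|\rho\|_{L^3}\le CN^{-2}K .
\]
As $|\eta\,m_{\le N}\hf|_2\le CN^{1-\beta}$, inequality \eqref{direct} yields
\[
|\cN(m_{\le N},E_{>N})|\le CN^{-\beta}K^{1/2}.
\]
We insert these bounds into \eqref{trunc} with $\tau'=\tau+T$ and let $N\to\infty$. By \eqref{class} and monotone convergence, we obtain \eqref{apriori}.
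\smallskip

{\it Proof of \eqref{lyap}.} Now $\cT$ is finite almost everywhere, and we may apply Lemma~\ref{le:tri} with $g=E$. By \eqref{Psi}, $\|E\|_*\le C\cD^{1/2}$ and
\[
\|\Psi\|_{L^\infty}^{1/2}\,b^{3/4}\le C\,\cT^{1/4}\,b^{1/2}\,b^{1/4}\le C\,\cD^{1/2}b^{1/4}.
\]
Since $b\le\cD^{1/2}$ and $b\le C\cM^{1/2}\le C$, we get for $N\ge N_0$
\[
|\cN(m_{\le N},E)|\le\big(C\e+C_\e\,\cM^{1/8}\big)\cD .
\]
Choose $\e$, and then $\delta_0$, so that the right-hand side is at most $c_2\cD/2$ whenever $\cM\le\delta_0$. We let $N\to\infty$ in \eqref{trunc}. The integral of $\cD$ has finite expectation by \eqref{apriori}, so it can be moved to the left-hand side. This gives \eqref{lyap} with $c_0=c_2/2$.

Proposition~\ref{pr:stab} is proved, and so is Theorem~\ref{th:damp}. \qed

\section{Appendix}\label{s7}

We verify by the usual compactness method that the class of solutions in Section~\ref{s2} is not empty.

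\begin{prop}
Assume {\bf (G)} and {\bf (S)}. Let $f_0\le F$ be a probability density with $\iint v^2f_0\,dx\,dv<\infty$. Then there is a stochastic basis carrying a solution with $f(0)=f_0$.
\end{prop}

\begin{proof}
The Fej\'er means $G_n$ are smooth and satisfy $\|G_n'\|_{L^\infty}\le\|G'\|_{L^\infty}$. Consider the system
\[
dX=V\,dt,\qquad dV=E^n(t,X)\,dt+\sum_j\s_j(X)\,dW^j,\qquad E^n=-G_n'*\rho^n,
\]
where $\rho^n(t)$ is the spatial marginal of the image $f^n(t)$ of $f_0$ under the flow. The coefficients are Lipschitz in $(X,V)$ and, for the Wasserstein distance, in $f^n$. Picard iteration therefore gives an adapted solution (cf.\ \cite{KX}).

The It\^o and Stratonovich forms of this system coincide, and the vector fields $(v,E^n)$ and $(0,\s_j)$ are smooth and divergence free. So the flow preserves Lebesgue measure \cite[Section 4.3]{Ku}. Hence $f^n\le F$, and It\^o's formula shows that $f^n$ satisfies \eqref{weak} with $E^n$ in place of $E$.

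Along each trajectory, $V(t)-V(0)$ is the sum of a Brownian motion of variance $q$ and a drift bounded by $\|G'\|_{L^\infty}$. Thus \eqref{class} holds uniformly in $n$. For $\varphi\in C_c^\infty$ and $|t-s|\le1$, equation \eqref{weak} also gives
\[
\EE|\langle\varphi,f^n(t)-f^n(s)\rangle|^4\le C_\varphi|t-s|^2 .
\]
It follows that the laws of $f^n$ are tight in the space of weakly continuous paths of probability measures. By Skorokhod's theorem, we may assume that a subsequence of $(f^n,W^n)$ converges almost surely on another probability space, where the $W^n$ are copies of $(W^j)$. The limit $f$ inherits \eqref{class}.

If $y_n\to y$ and $G'$ is continuous at $y$, then $G_n'(y_n)\to G'(y)$. Since $\rho(t)$ has no atoms, this implies that $E^n(t)\to E(t)$ uniformly on $\TT$. We can therefore pass to the limit in the drift of \eqref{weak}, in the quadratic variation of its martingale part, and in the covariations of this martingale with the Brownian motions. This identifies the limiting martingale with the stochastic integral in \eqref{weak}.
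\end{proof}

\end{document}
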